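\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{NN}[thm]{}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\Ab}{\overline{A}}
\newcommand{\Aas}{A_{\rm as}}
\newcommand{\cS}{{\cal S}}
\newcommand{\id}{{\rm id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\diag}{diag}

\title{Asymptotic Unitary Equivalence and Classification of Simple Amenable $C^*$-algebras without the Universal Coefficient Theorem}
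\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a unital separable amenable \CA, and let $A$ be a unital separable simple \CA\ with strict comparison and uniform property $\Gamma$, for example a finite exact ${\cal Z}$-stable one. We classify the unital monomorphisms from $C$ to $A$ up to asymptotic unitary equivalence. We assume neither that $C$ is simple nor that it satisfies the Universal Coefficient Theorem (UCT). The invariant consists of the $KK$-class, the map on traces and a rotation class, and its range is determined. Under the UCT the rotation class is the usual rotation map, so that H.~Lin's criterion holds for all such $C$ and $A$.

We also show that every trace map $\gamma$ has a canonical class $[\gamma]\in KK(C,\Ab)$, where $\Ab$ is the uniform tracial completion of $A$. Two finite unital separable simple amenable ${\cal Z}$-stable \CA s are isomorphic if and only if there are a unit-preserving $KK$-equivalence and an affine homeomorphism of the trace spaces which give the same element of this group.
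\end{abstract}

\section{Introduction}

Classification theorems for \CA s rest on classification theorems for the homomorphisms between them. Two unital homomorphisms $\phi,\psi:C\to A$ are \emph{asymptotically unitarily equivalent}, written $\phi\sim\psi$, if there is a continuous path of unitaries $\{u_t:t\ge0\}$ in $A$ such that
$$
\lim_{t\to\infty}u_t\psi(c)u_t^*=\phi(c)\quad\text{for all }c\in C.
$$
For purely infinite simple amenable \CA s, the theorem of Kirchberg and Phillips (see \cite{Ph}) says that $KK$-theory decides this relation. It also classifies the algebras, and the UCT is needed only to compute the invariant. In this paper we prove a theorem of this kind for finite \CA s.

In the finite case there are two further obstructions, the traces and the rotation map of Kishimoto and Kumjian \cite{KK}. H.~Lin \cite{Lin} proved the following for unital separable simple \CA s $C$ and $A$ of tracial rank at most one, with $C$ amenable and satisfying the UCT. Two unital monomorphisms are asymptotically unitarily equivalent exactly when they agree in $KK(C,A)$, on traces and on $U(C)/CU(C)$, and their rotation map $\overline R_{\phi,\psi}$ vanishes. There are versions for AH domains and targets of tracial rank zero or one (\cite{Lin0}, \cite{LN}), and for certain UHF-stable algebras of generalized tracial rank at most one (\cite[\S\S27--28]{GLN}). All these results use the UCT and an internal approximation structure of both algebras. The abstract classification of embeddings by Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW} dispenses with such structure, but it concerns approximate unitary equivalence and it assumes the UCT. The same holds for the uniqueness theorems in \cite{HW}.

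Without the UCT, the closest result is due to Schafhauser \cite{Sch2}. He proved that two unital separable simple amenable ${\cal Z}$-stable \CA s are isomorphic if some unital embedding of one into the other is invertible in $KK$-theory and on traces. There the embedding has to be given. He asked for a compatibility condition between $KK$-theory and traces under which the invariant alone would give an isomorphism (see the discussion of Conjecture D in \cite{Sch2}). We supply such a condition.

Let $C$ be any unital separable amenable \CA. Let $A$ belong to the class $\cS$ of unital separable simple \CA s with strict comparison and uniform property $\Gamma$ (see \ref{class}). This class contains the finite exact ${\cal Z}$-stable ones, and also the infinite dimensional targets in \cite{Lin}. Let $\imath:A\to\Ab$ be the inclusion into the uniform tracial completion. Every continuous affine map $\gamma:T(A)\to T(C)$ is induced by a homomorphism $C\to\Ab$. We show that the class of this homomorphism in $KK(C,\Ab)$ depends only on $\gamma$, and denote it by $[\gamma]$. Our results are the following.

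\begin{enumerate}
\item[(I)] A pair $(\kappa,\gamma)$, with $\kappa\in KK(C,A)$, is induced by a unital monomorphism if and only if $\kappa$ preserves the unit, every $\gamma(\tau)$ is faithful, and $\imath_*\kappa=[\gamma]$ (Theorem \ref{exist}).

\item[(II)] Two unital monomorphisms inducing the same pair have a rotation class $\rot(\phi,\psi)$ in an explicit quotient $\Rot(C,A)$ of $KK^1(C,\Ab)$. It vanishes if and only if $\phi\sim\psi$, and for a given $\phi$ every element of $\Rot(C,A)$ occurs (Theorem \ref{main}).

\item[(III)] If $C$ satisfies the UCT, then $\phi\sim\psi$ if and only if $[\phi]=[\psi]$, $\phi_T=\psi_T$ and $\overline R_{\phi,\psi}=0$ (Corollary \ref{uct}). This is the main theorem of \cite{Lin}, with no hypothesis on tracial ranks and no simplicity of $C$.

\item[(IV)] For finite unital separable simple amenable ${\cal Z}$-stable \CA s, an invertible unit-preserving pair $(\kappa,\gamma)$ is induced by an isomorphism if and only if $\imath_*\kappa=[\gamma]$ (Theorem \ref{iso}).
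\end{enumerate}

We do not compute $KK^*(C,\Ab)$ when $C$ is not known to satisfy the UCT. So Conjecture D of \cite{Sch2} in its literal form, which asks only for compatibility on $K_0$, remains open. Proposition \ref{sharp} shows that the version of (I) with compatibility only on $K_0$ would imply an open case of the UCT.

The proof follows the trace-kernel method of \cite{Sch1} and \cite{CGSTW}, with paths in place of sequences. Section 5 adapts their classification of lifts, using Szab\'o's $KK$-uniqueness theorem \cite{Sz}. The Cuntz pair in Definition \ref{defrot} is the path analogue of the secondary invariant of \cite{Sch2}. We pass from asymptotic morphisms to homomorphisms by Kirchberg's reparametrization argument (see \cite[1.3.7]{Ph}). There are two new steps. The first is an infinite summation argument in Section 4, which turns approximate equivalence in the trace norm into equality in $KK$-theory. The second is the observation in Section 6 that compatibility in $KK(C,\Ab)$, rather than in a sequence algebra, yields a lift whose class is invariant under all reparametrizations.

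\section{Preliminaries}

\begin{NN}
Throughout, $C$ is a unital separable amenable (that is, nuclear) \CA. We write $\Ad u(x)=uxu^*$. For a unital \CA\ $A$, let $T(A)$ be its tracial state space and $\rho_A:K_0(A)\to\Aff(T(A))$ the pairing map. A unital homomorphism $\phi:C\to A$ induces $\phi_T:T(A)\to T(C)$. We call a continuous affine map $\gamma:T(A)\to T(C)$ \emph{faithful} if every $\gamma(\tau)$ is faithful. Put
$$
\|a\|_2=\sup_{\tau\in T(A)}\tau(a^*a)^{1/2},\qquad d_\tau(a)=\lim_{n}\tau(a^{1/n})\quad(a\ge0).
$$
We write $\precsim$ for Cuntz subequivalence. We use two standard facts about it. If $\|a-b\|<\ep$, then $(a-\ep)_+\precsim b$. If $a\precsim b$ in $A$ and $\ep>0$, then $(a-\ep)_+=y^*y$ for some $y\in\overline{bA}$.
\end{NN}

\begin{NN}\label{class}
Denote by $\cS$ the class of unital separable simple \CA s $A$ with $T(A)\ne\emptyset$ which have the following two properties.

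(a) \emph{Strict comparison}: if $a,b\in M_k(A)_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$, then $a\precsim b$.

(b) \emph{Uniform property $\Gamma$} (\cite{CETWW}): for each $k$, the uniform tracial ultrapower of $A$ contains projections $p_1,\dots,p_k$ which commute with $A$, have sum $1$, and satisfy $\tau(ap_i)=\tau(a)/k$ for all $a\in A$ and all limit traces $\tau$.

The class $\cS$ is closed under passing to matrix algebras. It contains every finite unital separable simple exact ${\cal Z}$-stable \CA\ (\cite{Ro}, \cite{Ha}, \cite{CETWW}). It also contains every infinite dimensional unital separable simple \CA\ of tracial rank at most one, by \cite[\S9]{GLN} for (a) and tracial approximate divisibility \cite[Theorem 5.4]{Lin1} for (b). \emph{From now on $A\in\cS$.}

Given a finite set ${\cal F}\subset A$ and $\ep>0$, there is a continuous path $p(s)$ of positive contractions in $A$ from $0$ to $1$ such that
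\begin{equation}\label{gamma}
\|p(s)^2-p(s)\|_2<\ep\quad\text{and}\quad\|[p(s),a]\|_2<\ep\quad\text{for all }s\text{ and all }a\in{\cal F}.
\end{equation}
Indeed, take $k>\ep^{-2}$, represent $p_1,\dots,p_k$ by orthogonal positive contractions, and join $0,\ p_1,\ p_1+p_2,\dots,\ p_1+\dots+p_{k-1},\ 1$ by line segments.
\end{NN}

\begin{NN}
Let $A^\infty$ be the quotient of $\ell^\infty(A)$ by the $\|\cdot\|_2$-null sequences. The \emph{uniform tracial completion} $\Ab\subset A^\infty$ is the image of the bounded $\|\cdot\|_2$-Cauchy sequences (\cite{Oz}, \cite{TC}). Let $\imath:A\to\Ab$ be the inclusion. Each $\tau\in T(A)$ extends to $\Ab$ by continuity, and the unit ball of $\Ab$ is $\|\cdot\|_2$-complete. For a unital homomorphism $\theta:C\to\Ab$ we define $\theta_T:T(A)\to T(C)$ using these extensions.
\end{NN}

By \cite[Theorem 1.4]{TC}, property $\Gamma$ gives complemented partitions of unity, so the following results apply.

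\begin{thm}\label{facts}
{\rm (1) (\cite[Theorem D]{TC})} Every continuous affine map $T(A)\to T(C)$ equals $\theta_T$ for some unital homomorphism $\theta:C\to\Ab$. Any two such $\theta$ are approximately unitarily equivalent in $\|\cdot\|_2$.

{\rm (2) (\cite[Proposition 2.1]{CETW})} If $S\subset A^\infty$ is separable and self-adjoint, then every unitary in $A^\infty\cap S'$ is $e^{ih}$ for some $h=h^*\in A^\infty\cap S'$ with $\|h\|\le\pi$.

{\rm (3) (\cite{Ev})} $\Ab$ has strict comparison with respect to $T(A)$.

{\rm (4) (\cite{TC}; see \cite[Theorem D]{ET})} The pairing $\rho_{\Ab}:K_0(\Ab)\to\Aff(T(A))$ is an isomorphism.
\end{thm}

\begin{NN}
For nonseparable $D$, the group $KK(C,D)$ is the inductive limit of the groups $KK(C,D_0)$ over separable $D_0\subset D$ (see \cite[Appendix B]{CGSTW}). Since $C$ is amenable, $KK(C,\cdot)$ agrees with $E$-theory, and so every extension gives a natural six-term exact sequence (see \cite{Bl}). Inclusions of full corners induce isomorphisms. Conjugation by an isometry of the multiplier algebra induces the identity.

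Two homomorphisms $\alpha,\beta:C\to D$ which agree modulo an ideal $I$ form a \emph{Cuntz pair}. They have a class $[\alpha,\beta]\in KK(C,I)$, whose image in $KK(C,D)$ is $[\alpha]-[\beta]$. This class is homotopy invariant and additive under orthogonal sums, and $[\alpha,\beta]+[\beta,\beta']=[\alpha,\beta']$.

An extension $D$ with ideal $I$ is \emph{purely large} if, for each $x\in D\setminus I$, the algebra $\overline{xIx^*}$ contains a stable subalgebra which is full in $I$. We call $\beta:C\to M(I)/I$ \emph{large} if its unital extension to the forced unitization of $C$ is injective and defines a purely large extension.
\end{NN}

\begin{thm}\label{abs}
Let $I$ be separable and stable, and let $\beta:C\to M(I)/I$ be large. A lift of $\beta$ will mean a homomorphism $C\to M(I)$ which induces $\beta$.

{\rm (1)} If the class of $\beta$ in $KK^1(C,I)$ is zero, then $\beta$ has a lift.

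{\rm (2)} If $s$ is a lift and $x\in KK(C,I)$, there is a lift $s'$ with $[s',s]=x$.

{\rm (3)} If $s,s'$ are lifts and $[s',s]=0$, there is a continuous path of unitaries $u_t\in1+I$ with $\Ad u_t\circ s\to s'$ in the point-norm topology.
\end{thm}

Indeed, $\beta$ is absorbing by the theorem of Elliott and Kucerovsky \cite{EK}, in the form given in \cite{Ga}. This gives (1), and it implies that every lift is an absorbing representation. Then (2) is the existence theorem for Cuntz pairs (\cite{Th}; see \cite[\S5]{CGSTW}), and (3) is \cite[Theorem A]{Sz}.

\begin{NN}\label{paths}
Put $A_b=C_b([0,\infty),A)$ and $A_0=C_0([0,\infty),A)$, and regard $A$ as the algebra of constant functions. Let
$$
P=\{f\in A_b: f(t)\text{ converges in }(\Ab,\|\cdot\|_2)\text{ as }t\to\infty\}.
$$
The homomorphism $\lim:P\to\Ab$ is surjective. Let $N$ be its kernel, which is an ideal of $A_b$. Put
$$
\Aas=A_b/A_0,\qquad E=P/A_0,\qquad J=N/A_0,
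$$
and let $q:\Aas\to\Aas/J$ be the quotient map. We have an extension
\begin{equation}\label{tk}
0\to J\to E\stackrel{q}{\to}\Ab\to0,
\end{equation}
with boundary map $\partial:KK^1(C,\Ab)\to KK(C,J)$. Write $\jmath:A\to E$ for the inclusion.

Unitaries of $\Aas$ lift to unitaries of $A_b$. So $\phi\sim\psi$ if and only if $\phi$ and $\psi$ are unitarily equivalent in $\Aas$. Since $A_0$ is contractible, dividing by it does not change $KK(C,\cdot)$. Evaluation at $0$ therefore shows that
\begin{equation}\label{inj}
KK(C,A)\to KK(C,\Aas)\ \text{ is injective.}
\end{equation}

A \emph{reparametrization} is a continuous map $r:[0,\infty)\to[0,\infty)$ with $r(t)\to\infty$. It induces an endomorphism $\hat r(f)=f\circ r$ of $\Aas$. This endomorphism preserves $E$ and $J$, fixes $A$, and induces the identity on $\Ab$.
\end{NN}

\section{Homotopy lemmas in the trace norm}

\begin{lem}\label{conn}
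If $\theta:C\to\Ab$ is a unital homomorphism, then the unitary group of $(\Aas/J)\cap\theta(C)'$ is path connected.
\end{lem}

\begin{proof}
Let $w$ be a unitary in this algebra, represented by $f\in A_b$. Choose $0=t_0<t_1<\cdots\to\infty$ such that $f$ varies by at most $1/2$ in norm on each $[t_n,t_{n+1}]$. The sequence $(f(t_n))$ defines a unitary in $A^\infty\cap\theta(C)'$. By \ref{facts}(2) it equals $e^{ih}$, where $h$ commutes with $\theta(C)$ and is represented by a bounded self-adjoint sequence $(h_n)$.

Let $\{a_k\}$ be dense in $A$. Choose a path $p_n(t)$, $t\in[t_n,t_{n+1}]$, as in (\ref{gamma}) for the set $\{h_n,h_{n+1},a_1,\dots,a_n\}$ and $\ep=1/(n+1)$. Define a bounded linear map $\Lambda:\ell^\infty(A)\to A_b$ by
$$
\Lambda(x)(t)=(1-p_n(t))x_n+p_n(t)x_{n+1},\qquad t\in[t_n,t_{n+1}].
$$
It sends $\|\cdot\|_2$-null sequences into $N$, so it induces $\bar\Lambda:A^\infty\to\Aas/J$. By (\ref{gamma}), $\bar\Lambda$ is a unital homomorphism on $C^*(1,h)$. The $p_n(t)$ asymptotically commute in $\|\cdot\|_2$ with every element of $A$, hence with every element of $\Ab$. So $\bar\Lambda(h)$ commutes with $\theta(C)$. Finally,
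$$
\|w-e^{i\bar\Lambda(h)}\|\le\|f-\Lambda((f(t_n))_n)\|\le1<2.
$$
Hence $w$ is connected to $1$ in the relative commutant.
\end{proof}

\begin{NN}\label{exp}
By \ref{facts}(2), every unitary of $\Ab$ is a $\|\cdot\|_2$-limit of unitaries $e^{ih}$ with $h\in A_{s.a.}$ and $\|h\|\le\pi$. For such $h$, functional calculus gives $\|h\|_2\le\frac\pi2\|e^{ih}-1\|_2$.
\end{NN}

Fix a dense sequence $\{c_k\}$ in the unit ball of $C$. The next lemma gives a path of bounded speed in norm along which convergence in $\|\cdot\|_2$ is as fast as we wish.

\begin{lem}\label{fast}
Let $\theta_0,\theta_1:C\to\Ab$ be unital homomorphisms with $(\theta_0)_T=(\theta_1)_T$, and let $\{\dt_n\}$ be a decreasing sequence of positive numbers. There is a piecewise smooth, $2\pi$-Lipschitz path $v:[0,\infty)\to U(A)$ with $v(0)=1$ such that
$$
\|\Ad v(t)(\theta_0(c_k))-\theta_1(c_k)\|_2\le\dt_n\qquad\text{whenever }t\ge n\ge k\ge1.
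$$
\end{lem}

\begin{proof}
Put $\ep_n=\dt_n/16$. There are a finite set ${\cal G}_n\supset\{c_1,\dots,c_n\}$ in the unit ball of $C$ and $\eta_n\in(0,\ep_n)$ with the following property. If $w\in U(A)$ and $\|[w,\theta_1(c)]\|_2<\eta_n$ on ${\cal G}_n$, then there is $h\in A_{s.a.}$ with
\begin{equation}\label{hl}
\|h\|\le\pi,\qquad\|w-e^{ih}\|_2<\ep_n,\qquad\|[h,\theta_1(c_k)]\|_2<\ep_n\quad(k\le n).
\end{equation}
Otherwise a sequence of counterexamples would contradict \ref{facts}(2) with $S=\theta_1(C)$. We may assume that ${\cal G}_n$ increases and $\eta_n$ decreases.

We construct $v$ inductively so that
\begin{equation}\label{ind}
\|\Ad v(n)(\theta_0(c))-\theta_1(c)\|_2<\eta_n/2\quad\text{for }c\in{\cal G}_n.
\end{equation}
By \ref{facts}(1) and \ref{exp}, we can start with $v(t)=e^{ith_0}$ on $[0,1]$, where $\|h_0\|\le\pi$.

Suppose that $v$ is defined on $[0,n]$. Choose $u\in U(A)$ with $\|\Ad u(\theta_0(c))-\theta_1(c)\|_2<\eta_{n+1}/4$ on ${\cal G}_{n+1}$, and put $w=uv(n)^*$. Then $\|[w,\theta_1(c)]\|_2<\eta_n$ on ${\cal G}_n$, so there is $h$ as in (\ref{hl}). By \ref{exp}, choose $h'\in A_{s.a.}$ with $\|h'\|\le\pi$ and $\|we^{-ih}-e^{ih'}\|_2<\eta_{n+1}/8$. Then $\|h'\|_2\le\pi\ep_n$. Define
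$$
v(n+s)=e^{ish'}e^{ish}v(n),\qquad s\in[0,1].
$$
Since $\|v(n+1)-u\|_2<\eta_{n+1}/8$, we have (\ref{ind}) for $n+1$. For $k\le n$,
$$
\|[e^{ish'}e^{ish},\theta_1(c_k)]\|_2\le2\|h'\|_2+\ep_n\le8\ep_n.
$$
So the error at $c_k$ on $[n,n+1]$ is at most $8\ep_n+\eta_n/2\le\dt_n$.
\end{proof}

\section{The $KK$-class of a trace map}

In a II$_\infty$ factor, an operator with finite $L^2$-norm lies in the ideal generated by the finite projections (Breuer's compact operators \cite{Br}). We need a substitute for this fact over $\Ab$ and over $P$.

\begin{NN}\label{module}
Let $D$ be $\Ab$ or $P$. On $\Ab$ we consider the seminorm $\|\cdot\|_2$. On $P$ we consider the seminorms
$$
\|f\|_2=\sup_t\|f(t)\|_2\quad\text{and}\quad\sup_{t\le m}\|f(t)\|,\quad m=1,2,\dots.
$$
We say that a sequence in $D$ \emph{$\sigma$-converges} if it is norm bounded and converges in these seminorms. In both cases the closed unit ball is complete, and the seminorms are monotone on positive elements.

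Consider the sequences $\xi=(\xi_n)_{n\ge0}$ in $D$ for which $\sum_n\xi_n^*\xi_n$ $\sigma$-converges. They form a right $D$-module, because $(\xi_n+\zeta_n)^*(\xi_n+\zeta_n)\le2\xi_n^*\xi_n+2\zeta_n^*\zeta_n$. By polarization, $\langle\xi,\zeta\rangle=\sum_n\xi_n^*\zeta_n$ $\sigma$-converges, and it is a $D$-valued inner product. Let $H$ be the completed Hilbert $D$-module, and let ${\cal K}(H)$ be its algebra of compact operators.

Every bounded sequence $(x_n)$ in $D$ gives an adjointable operator $\diag(x_n)$ on $H$, and the unilateral shift $S$ is an adjointable isometry. The vector $(1,0,0,\dots)$ has inner product $1$ with itself. So $p=1-SS^*$ is a full projection in ${\cal K}(H)$, with corner $D$.

Suppose that $(y_n)$ is bounded, $y_n^*y_m=0$ for $n\ne m$, and $\sum_ny_ny_n^*$ $\sigma$-converges. Then $\xi=(y_n^*)\in H$, and
\begin{equation}\label{rank}
\diag(y_n^*y_n)=\xi\langle\xi,\cdot\rangle\in{\cal K}(H).
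\end{equation}
\end{NN}

\begin{NN}\label{rate}
Since $A$ is infinite dimensional, it contains mutually orthogonal nonzero positive contractions $e_0,e_1,\dots$. By simplicity, $\min_\tau\tau(e_n)>0$. Fix a decreasing sequence with
$$
0<\dt_n\le2^{-n}\min_{\tau\in T(A)}\tau(e_n).
$$
Let $B$ be $A$ or $\Ab$, and let $K,\ep>0$. For all large $n$, depending only on $K$ and $\ep$, the following holds:
\begin{equation}\label{small}
b\in B_+,\ \|b\|_2\le K\dt_n\quad\Longrightarrow\quad(b-2\ep)_+=y^*y\ \text{ for some }y\in\overline{e_nB}.
\end{equation}
Indeed, $d_\tau((b-\ep)_+)\le K^2\dt_n^2/\ep^2\le d_\tau(e_n)/2$, and strict comparison applies.
\end{NN}

\begin{lem}\label{compact}
Let $(x_n)$ be a bounded sequence in $D$ with $\|x_n\|_2\le K\dt_n$ for all large $n$. If $D=P$, assume also that $x_n\in A+N$ and that $x_n$ vanishes on $[0,n]$. Then $\diag(x_n)\in{\cal K}(H)$.
\end{lem}

\begin{proof}
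Finitely many coordinates may be ignored. Also, $\diag(x_n)$ is compact if $\diag(|x_n|)$ is. Fix $\ep>0$.

Let $D=\Ab$. By (\ref{small}), for large $n$ we have $(|x_n|-2\ep)_+=y_n^*y_n$ with $y_n\in\overline{e_n\Ab}$. The elements $y_ny_n^*$ are mutually orthogonal, and $\|y_ny_n^*\|_2=\|y_n^*y_n\|_2\le K\dt_n$. So their sum $\sigma$-converges. By (\ref{rank}), $\diag(|x_n|)$ is within $2\ep$ of ${\cal K}(H)$.

Let $D=P$. Put $a_n=\lim x_n\in A$. Let $\chi_n:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,n]$ and to $1$ on $[n+1,\infty)$. Write $x_n=\chi_na_n+x_n'$, so that $x_n'\in N$. Both summands are bounded, vanish on $[0,n]$, and have $\|\cdot\|_2$ at most $2K\dt_n$. We treat them separately.

For the first, take $y_n=\chi_n^{1/2}z_n$, where $z_n\in\overline{e_nA}$ and $z_n^*z_n=(|a_n|-2\ep)_+$. Then $\|y_n^*y_n-\chi_n|a_n|\|\le2\ep$.

For the second, fix a large $n$ and put $b=|x_n'|$. Choose $n=t_0<t_1<\cdots\to\infty$, with piecewise linear partition of unity $\{f_i\}$ on $[n,\infty)$, such that $\|b(t)-b(t_i)\|\le\ep$ on the support of $f_i$. By (\ref{small}), choose $z_i'\in\overline{e_nA}$ with $(z_i')^*z_i'=(b(t_i)-2\ep)_+$. Note that $z_0'=0$ and $\|z_i'\|_2\to0$. Hence
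$$
y_n'=\sum_{i\ {\rm even}}f_i^{1/2}z_i'\quad\text{and}\quad y_n''=\sum_{i\ {\rm odd}}f_i^{1/2}z_i',
$$
extended by zero on $[0,n]$, belong to $N$. Moreover $\|b-(y_n')^*y_n'-(y_n'')^*y_n''\|\le3\ep$.

The series $\sum_n y_ny_n^*$, and the corresponding series for $y_n'$ and $y_n''$, have mutually orthogonal bounded terms. They are locally finite in $t$, and their $n$th terms have $\|\cdot\|_2$ at most $2K\dt_n$. So they $\sigma$-converge, and (\ref{rank}) applies. Since $\ep$ was arbitrary, the lemma follows.
\end{proof}

The following is an Eilenberg swindle.

\begin{lem}\label{swindle}
Let $\omega$ and $\omega_s$, $s\ge0$, be homomorphisms from $C$ to $D$ such that $s\mapsto\omega_s(c)$ is uniformly norm continuous for each $c$. Suppose that $\diag(\omega_{n+s}(c)-\omega(c))\in{\cal K}(H)$ for all $s\in[0,1]$ and all $c$ in a generating set of $C$. Then $[\omega_0]=[\omega]$ in $KK(C,D)$.
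\end{lem}

\begin{proof}
Put $\alpha_s=\diag(\omega_{n+s})$ and $\beta=\diag(\omega)$. The pairs $(\alpha_s,\beta)$, $s\in[0,1]$, form a point-norm continuous homotopy of Cuntz pairs for the ideal ${\cal K}(H)$. So $[\alpha_0,\beta]=[\alpha_1,\beta]$.

Let $i:D\to p{\cal K}(H)p\subset{\cal K}(H)$ be the corner inclusion. Then $\alpha_0=i\circ\omega_0+\Ad S\circ\alpha_1$ and $\beta=i\circ\omega+\Ad S\circ\beta$. Therefore
$$
[\alpha_0,\beta]=i_*([\omega_0]-[\omega])+[\alpha_1,\beta].
$$
Since $i_*$ is an isomorphism, $[\omega_0]=[\omega]$.
\end{proof}

\begin{thm}\label{sum}
{\rm (1)} If $\theta_0,\theta_1:C\to\Ab$ are unital homomorphisms with $(\theta_0)_T=(\theta_1)_T$, then $[\theta_0]=[\theta_1]$ in $KK(C,\Ab)$.

{\rm (2)} $K_1(\Ab)=0$.

{\rm (3)} Let $\phi,\psi:C\to A$ be unital homomorphisms with $\phi_T=\psi_T$. There is a piecewise smooth Lipschitz path $v:[0,\infty)\to U(A)$ with $v(0)=1$ such that $\Psi=\Ad v\circ\psi$ satisfies $\Psi(c)-\phi(c)\in N$ for all $c\in C$, and
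$$
[\Psi]=[\psi]\quad\text{in }KK(C,P).
$$
\end{thm}

\begin{proof}
(1) Take $v$ from \ref{fast} for the sequence $\{\dt_n\}$ of \ref{rate}. Put $\omega_s=\Ad v(s)\circ\theta_0$ and $\omega=\theta_1$. Apply \ref{compact} and \ref{swindle} with the generating set $\{c_k\}$.

(2) Replacing $A$ by $M_k(A)$, it suffices to consider $u\in U(\Ab)$. Put $v(0)=1$. Inductively, use \ref{exp} to choose $h_n$ with $\|h_n\|\le\pi$ and $\|uv(n)^*-e^{ih_n}\|_2<\dt_{n+1}$, and put $v(n+s)=e^{ish_n}v(n)$ for $s\in[0,1]$. For $n\ge1$ we have $\|v(n)-u\|_2<\dt_n$ and $\|h_n\|_2\le\pi\dt_n$, so $\|v(n+s)-u\|_2\le5\dt_n$. Apply \ref{compact} and \ref{swindle} to the homomorphisms $C(\T)\to\Ab$ defined by $v(s)$ and by $u$. We get $[u]=[v(0)]=0$.

(3) Take $v$ from \ref{fast} for $\theta_0=\imath\circ\psi$, $\theta_1=\imath\circ\phi$ and the sequence of \ref{rate}. Define $\omega_s:C\to P$ by
$$
\omega_s(c)(t)=\Psi(c)(\min\{s,t\}),
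$$
and put $\omega=\Psi$. Then $\omega_0=\psi$, and $s\mapsto\omega_s(c)$ is Lipschitz. The function $\omega_{n+s}(c_k)-\Psi(c_k)$ lies in $A+N$ and vanishes on $[0,n]$. For $n\ge k$ it has $\|\cdot\|_2$ at most $2\dt_n$. Apply \ref{compact} and \ref{swindle} with $D=P$.
\end{proof}

\begin{df}\label{defgamma}
For a continuous affine map $\gamma:T(A)\to T(C)$, put $[\gamma]=[\theta]\in KK(C,\Ab)$, where $\theta:C\to\Ab$ is any unital homomorphism with $\theta_T=\gamma$. This is well defined by \ref{facts}(1) and \ref{sum}(1).
\end{df}

\section{Lifting homomorphisms}

In this section $\theta:C\to\Ab$ is a unital homomorphism with $\theta_T$ faithful. Put $E_\theta=q^{-1}(\theta(C))\subset E$. We have an extension
$$
0\to J\stackrel{j}{\to}E_\theta\stackrel{\pi}{\to}C\to0.
$$

\begin{lem}\label{compare}
If $b\in J_+$ and $x\in(E_\theta)_+\setminus J$, then $b$ is a limit of elements $d^*xd$ with $d\in J$.
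\end{lem}

\begin{proof}
We may assume that $b$ and $x$ are represented by paths $b(t)$ and $x(t)$ of positive contractions. Since $\theta_T$ is faithful and $T(A)$ is compact, there is $\dt\in(0,1)$ with $\tau(x(t))\ge2\dt$ for all $\tau$ and all large $t$. Let $g:[0,1]\to[0,1]$ be continuous, with $g(0)=0$ and $g=1$ on $[\dt,1]$. Put $e=g(x)$.

Fix $\ep\in(0,1)$. Choose $t_0$ such that $\tau(x(t))\ge2\dt$ and $\tau(b(t))<\ep^2\dt/2$ for all $t\ge t_0$ and all $\tau$. Choose $t_0<t_1<\cdots\to\infty$ such that $b$ and $e$ vary by at most $\ep$ on each $[t_n,t_{n+1}]$. Put $y_{-1}=0$. We construct $y_n\in A$ with
\begin{equation}\label{yn}
y_n^*y_n=(b(t_n)-2\ep)_+,\qquad\|(1-e(t_n))y_n\|\le\ep,\qquad\|y_{n-1}^*y_n\|\le\ep.
\end{equation}
Given $y_{n-1}$, put $m=(1-e(t_n))^2+y_{n-1}y_{n-1}^*$ and $z=(x(t_n)-\dt)_+$. Then $(1-e(t_n))z=0$ and $\tau(z)\ge\dt$. So
$$
\tau((\ep^2-m)_+)\ge\tau(z^{1/2}(\ep^2-m)z^{1/2})\ge\ep^2\dt-\tau(y_{n-1}y_{n-1}^*)>\ep^2\dt/2.
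$$
Hence $d_\tau((\ep^2-m)_+)>\dt/2$, while $d_\tau((b(t_n)-\ep)_+)\le\tau(b(t_n))/\ep<\dt/2$. By strict comparison there is $y_n\in\overline{(\ep^2-m)_+A}$ with $y_n^*y_n=(b(t_n)-2\ep)_+$. Then $y_n^*my_n\le\ep^2$, which gives (\ref{yn}).

Let $\{f_n\}$ be the piecewise linear partition of unity for $\{t_n\}$, and let $y\in\Aas$ be the class of $\sum_nf_n^{1/2}y_n$. By (\ref{yn}),
$$
\|y\|\le\sqrt2,\qquad\|y^*y-b\|\le4\ep,\qquad\|(1-e)y\|\le2\sqrt2\,\ep.
$$
So $\|y^*ey-b\|\le8\ep$. Thus $b\precsim e\precsim x$ in $\Aas$. Multiplying the implementing elements on the right by $b^{1/k}$, for large $k$, puts them in $J$.
\end{proof}

\begin{lem}\label{sep}
Every separable subset of $E_\theta$ lies in a separable unital subalgebra $D\subset E_\theta$ with the following properties. We have $\pi(D)=C$, and $I=D\cap J$ is a stable essential ideal of $D$. The homomorphism
$$
\beta:C\to M(M_2(I))/M_2(I),\qquad\beta(\pi(d))=\diag(d,0)+M_2(I),
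$$
and its restriction to $\C1_C$, are large.
\end{lem}

\begin{proof}
We first find $D$, with $\pi(D)=C$ and $I\ne0$, such that
\begin{equation}\label{P}
b\precsim x\ \text{ in }D\qquad\text{for all }b\in I_+\text{ and }x\in D_+\setminus I.
\end{equation}
Note that $J\neq0$ by property $\Gamma$. Start with a separable unital $D_1$ which contains the given set, maps onto $C$, and meets $J$ nontrivially. Given $D_n$, choose countable dense sets $X_n\subset(D_n)_+$ and $Y_n\subset(D_n\cap J)_+$ containing those chosen earlier. By \ref{compare}, there is a separable $D_{n+1}\supset D_n$ in which $b\precsim(x'-1/m)_+$ whenever $b\in Y_n$, $x'\in X_n$, $m\ge1$ and $(x'-1/m)_+\notin J$. Let $D$ be the closure of $\bigcup_nD_n$. Then $\bigcup_nY_n$ is dense in $I_+$.

Given $x\in D_+\setminus I$, choose $m$ with $\|\pi(x)\|>2/m$ and $x'\in\bigcup_nX_n$ with $\|x-x'\|<1/m$. Then $(x'-1/m)_+\notin J$ and $(x'-1/m)_+\precsim x$. This proves (\ref{P}). In particular $I$ is essential.

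Next, (\ref{P}) implies that $L=\overline{xIx}$ is stable and full in $I$ for each $x\in D_+\setminus I$. Fullness is immediate. Let $h\in L_+$ be a contraction and let $\ep>0$. Choose $u\in C^*(h)$ with $0\le u\le1$ and $u(h-\ep)_+=(h-\ep)_+$. Then $x'=(1-u)x(1-u)$ lies in $\overline{xDx}$ and not in $I$. By (\ref{P}) there is $d\in\overline{Ih}$ with $\|d^*x'd-h\|<\ep$. The element $y=(x')^{1/2}d$ lies in $L$, and
$$
\|y^*y-h\|<\ep,\qquad(h-\ep)_+y=0.
$$
So $\|(y^*y)(yy^*)\|\le2\ep(1+\ep)$. By the criterion of Hjelmborg and R\o rdam \cite[\S2]{HR}, $L$ is stable. Taking $x=1$, we see that $I$ is stable.

The extension defined by the unitization of $\beta$ is $\widetilde D=\diag(D,\C)+M_2(I)$. Let $x\in\widetilde D_+\setminus M_2(I)$ and $b\in M_2(I)_+$. Some diagonal entry $x_{ii}$ lies in $D_+\setminus I$. Also $b\le2\diag(b_{11},b_{22})$, and by stability the latter is Cuntz equivalent to an element of $I_+$. Hence $b\precsim x_{ii}\precsim x$, and the implementing elements can be taken in $M_2(I)$. So $\widetilde D$ satisfies (\ref{P}) for the ideal $M_2(I)$. By the preceding paragraph it is purely large, and so is its subextension $\diag(\C,\C)+M_2(I)$.
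\end{proof}

A \emph{lift of $\theta$} is a unital homomorphism $\lambda:C\to E_\theta$ with $\pi\circ\lambda=\id_C$.

\begin{thm}\label{lifts}
{\rm (1)} If $\sigma\in KK(C,E_\theta)$ satisfies $\pi_*\sigma=[\id_C]$ and $\sigma_*[1]=[1]$, then $\sigma$ is the class of a lift of $\theta$.

{\rm (2)} Two lifts of $\theta$ have the same class in $KK(C,E_\theta)$ if and only if they are unitarily equivalent in $\Aas$.
\end{thm}

\begin{proof}
(1) Choose $D$, $I$ and $\beta$ as in \ref{sep}, so large that $\sigma$ comes from an element of $KK(C,D)$ with the same two properties. Call this element $\sigma$ again. Put
$$
D'=\diag(D,0)+M_2(I)\quad\text{and}\quad e=\diag(1,0).
$$
Then $D=eD'e$ is a full corner of $D'$, and $D'$ is the extension of $C$ defined by $\beta$. Its boundary map kills $[\id_C]=\pi_*\sigma$, so the class of $\beta$ is zero.

By \ref{abs}(1), the extension has a splitting $s:C\to D'$. The element $\sigma-[s]$ comes from $KK(C,M_2(I))$. By \ref{abs}(2), there is a splitting $s'$ with $[s']=\sigma$.

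The projections $s'(1)$ and $e$ agree modulo $M_2(I)$ and have the same class in $K_0(D')$. Since the extension splits, $K_0(M_2(I))\to K_0(D')$ is injective. So the Cuntz pair for $\C$ given by these projections has class zero. By \ref{abs}(3) for $\beta|_{\C1}$, some unitary in $1+M_2(I)$ conjugates $s'(1)$ to within distance less than $1$ of $e$. Hence some unitary $u\in1+M_2(I)$ conjugates $s'(1)$ to $e$. Then $\Ad u\circ s':C\to eD'e=D$ is a lift of $\theta$ with class $\sigma$.

(2) Suppose that $\lambda_1=\Ad w\circ\lambda_0$ with $w\in U(\Aas)$. Then $q(w)$ commutes with $\theta(C)$. By \ref{conn}, it is joined to $1$ by a path of unitaries commuting with $\theta(C)$. Lift this path to unitaries $w_s\in\Aas$ starting at $w$ and ending at some $w'\in1+J$. Then $\Ad w_s\circ\lambda_0$ is a homotopy of lifts from $\lambda_1$ to $\Ad w'\circ\lambda_0$. Since $w'\in E_\theta$, we get $[\lambda_1]=[\lambda_0]$.

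Conversely, suppose that $[\lambda_0]=[\lambda_1]$. Choose $D$ as in \ref{sep} so that this equality holds in $KK(C,D)$. By split exactness, $[\lambda_1,\lambda_0]=0$ in $KK(C,I)$. By \ref{abs}(3), a path of unitaries $U_s\in1+M_2(I)$ asymptotically conjugates $\diag(\lambda_0,0)$ to $\diag(\lambda_1,0)$. In particular $\|[U_s,e]\|\to0$. For large $s$, the unitary parts $u_s\in D$ of the elements $eU_se$ form a continuous path with $\Ad u_s\circ\lambda_0\to\lambda_1$.

It remains to replace this path by one unitary. Lift it to a bounded norm continuous path $\tilde u_s$ in $A_b$, and lift each $\lambda_i(c_k)$ to some $\tilde\lambda_i(c_k)\in A_b$. After reparametrizing $s$, we may assume that $\|u_s\lambda_0(c_k)-\lambda_1(c_k)u_s\|<1/n$ for $s\ge n\ge k$. By compactness of $[n,n+1]$, there are $T_1<T_2<\cdots\to\infty$ with the following property. For $t\ge T_n$ and $s\in[n,n+1]$, the element $\tilde u_s(t)$ is within $1/n$ of a unitary, and
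$$
\|\tilde u_s(t)\,\tilde\lambda_0(c_k)(t)-\tilde\lambda_1(c_k)(t)\,\tilde u_s(t)\|<1/n\qquad(k\le n).
$$
Let $s(t)$ increase linearly from $n$ to $n+1$ on $[T_n,T_{n+1}]$. Then $t\mapsto\tilde u_{s(t)}(t)$ defines a unitary of $\Aas$ which conjugates $\lambda_0$ to $\lambda_1$.
\end{proof}

\section{An existence theorem}

The first lemma is a form of Kirchberg's argument in \cite[1.3.7]{Ph}.

\begin{lem}\label{repar}
Let $\lambda:C\to\Aas$ be a unital homomorphism which is unitarily equivalent to $\hat r\circ\lambda$ for every reparametrization $r$. Then $\lambda$ is unitarily equivalent to a unital homomorphism $\phi:C\to A$.
\end{lem}

\begin{proof}
Represent $\lambda$ by a point-norm continuous path of unital completely positive maps $\lambda_t:C\to A$. Let ${\cal F}\subset C$ be finite and let $\ep>0$. We claim that there is $T$ such that every interval $[a,b]\subset[T,\infty)$ carries a continuous unitary path $w$ with
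$$
w(a)=1\quad\text{and}\quad\|\Ad w(t)(\lambda_t(c))-\lambda_a(c)\|<\ep\qquad(t\in[a,b],\ c\in{\cal F}).
$$
Otherwise there are intervals $[a_n,b_n]$, with $b_n<a_{n+1}$ and $a_n\to\infty$, which carry no such path. Choose a reparametrization $r$ equal to $a_n$ on $[a_n,b_n]$. By hypothesis there is a unitary path $v$ with $\Ad v(t)(\lambda_t(c))-\lambda_{r(t)}(c)\to0$ for all $c$. For large $n$, the path $w(t)=v(a_n)^*v(t)$ has the required property on $[a_n,b_n]$. This contradiction proves the claim.

Choose $T_1<T_2<\cdots\to\infty$, where $T_n$ is as in the claim for $\{c_1,\dots,c_n\}$ and $2^{-n}$. Let $w_n$ be a corresponding path on $[T_n,T_{n+1}]$. Put $u=1$ on $[0,T_1]$ and $u(t)=u(T_n)w_n(t)$ on $[T_n,T_{n+1}]$. For $t$ in the latter interval and $k\le n$,
$$
\|\Ad u(t)(\lambda_t(c_k))-\Ad u(T_n)(\lambda_{T_n}(c_k))\|<2^{-n}.
$$
So $\Ad u(t)\circ\lambda_t$ converges pointwise, and the limit is the required homomorphism.
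\end{proof}

\begin{prop}\label{real}
Let $\theta:C\to\Ab$ be a unital homomorphism with $\theta_T$ faithful, and let $\kappa\in KK(C,A)$ satisfy $\kappa_*[1]=[1]$. Suppose that $\sigma\in KK(C,E_\theta)$ has the following properties:

{\rm (a)} $\pi_*\sigma=[\id_C]$;

{\rm (b)} the image of $\sigma$ in $KK(C,E)$ is $\jmath_*\kappa$;

{\rm (c)} $\hat r_*\sigma=\sigma$ for every reparametrization $r$.

\noindent Then there are a unital monomorphism $\phi:C\to A$ and $v\in U(\Aas)$ such that $[\phi]=\kappa$, $\phi_T=\theta_T$, and $\Ad v\circ\phi$ is a lift of $\theta$ with class $\sigma$.
\end{prop}

\begin{proof}
By (a), the element $\sigma_*[1]-[1]\in K_0(E_\theta)$ comes from $K_0(J)$. By (b), it vanishes in $K_0(E)$. The map $K_0(J)\to K_0(E)$ is injective because $K_1(\Ab)=0$. Thus $\sigma_*[1]=[1]$, and by \ref{lifts}(1) there is a lift $\lambda$ with class $\sigma$.

Each $\hat r\circ\lambda$ is again a lift of $\theta$. By (c) and \ref{lifts}(2), it is unitarily equivalent to $\lambda$. By \ref{repar}, $\lambda=\Ad v\circ\phi$ for some unital homomorphism $\phi:C\to A$ and some $v\in U(\Aas)$. Then $\phi_T=\theta_T$, so $\phi$ is injective. By (b), $[\phi]$ and $\kappa$ have the same image in $KK(C,\Aas)$. By (\ref{inj}), $[\phi]=\kappa$.
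\end{proof}

\begin{thm}\label{exist}
Let $C$ be a unital separable amenable \CA\ and let $A\in\cS$. Let $\kappa\in KK(C,A)$, and let $\gamma:T(A)\to T(C)$ be continuous and affine. There is a unital monomorphism $\phi:C\to A$ with $[\phi]=\kappa$ and $\phi_T=\gamma$ if and only if $\kappa_*[1]=[1]$, $\gamma$ is faithful, and
$$
\imath_*\kappa=[\gamma]\quad\text{in }KK(C,\Ab).
$$
\end{thm}

\begin{proof}
The conditions are necessary, by \ref{defgamma} and the simplicity of $A$. Suppose that they hold, and choose $\theta:C\to\Ab$ with $\theta_T=\gamma$. For a homomorphism $f:B\to\Ab$, form the homotopy pullback
$$
Q(f)=\{(c,b,g)\in C\oplus B\oplus C([0,1],\Ab):\ g(0)=\theta(c),\ g(1)=f(b)\}.
$$
It is an extension of $C\oplus B$ by the suspension of $\Ab$. Up to sign, the boundary map $KK(C,C)\oplus KK(C,B)\to KK(C,\Ab)$ is $(x,y)\mapsto\theta_*x-f_*y$. Since $[\theta]=\imath_*\kappa$, there is $\sigma_0\in KK(C,Q(\imath))$ which maps to $([\id_C],\kappa)$.

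Now take $f=q:E\to\Ab$ and consider
$$
Q(\imath)\stackrel{\mu}{\longrightarrow}Q(q)\stackrel{\nu}{\longleftarrow}E_\theta,\qquad
\mu(c,a,g)=(c,\jmath(a),g),\quad\nu(x)=(\pi(x),x,q(x)).
$$
Both $E_\theta$ and $Q(q)$ are extensions of $C$. On the ideals, $\nu$ is the inclusion of $J$ into the mapping cone of $q$, whose quotient $C_0((0,1],\Ab)$ is contractible. So $\nu_*$ is an isomorphism. Put
$$
\sigma=\nu_*^{-1}\mu_*\sigma_0\in KK(C,E_\theta).
$$
The first two coordinates of $Q(q)$ give (a) and (b) of \ref{real}. A reparametrization acts on $Q(q)$ through the middle coordinate. This action is compatible with $\nu$ and fixes the range of $\mu$ pointwise. So (c) holds too, and \ref{real} gives $\phi$.
\end{proof}

The equation $\imath_*\kappa=[\gamma]$ implies the familiar condition
\begin{equation}\label{K0}
\rho_A(\kappa_*g)(\tau)=\rho_C(g)(\gamma(\tau))\qquad(g\in K_0(C),\ \tau\in T(A)).
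\end{equation}
Whether (\ref{K0}) suffices in general depends on an open case of the UCT; compare the ${\cal R}^\omega$-UCT problem in \cite[\S3]{STW}. Here ${\cal R}$ is the hyperfinite II$_1$ factor.

\begin{prop}\label{sharp}
Suppose that $C$ has a faithful tracial state. The following are equivalent.

{\rm (1)} The map $KK(C,{\cal R})\to\Hom(K_0(C),\R)$ is injective.

{\rm (2)} For every $A\in\cS$ with $\Ab\cong{\cal R}$, every pair $(\kappa,\gamma)$ with $\kappa_*[1]=[1]$, $\gamma$ faithful and {\rm (\ref{K0})} is induced by a unital monomorphism.
\end{prop}

\begin{proof}
That (1) implies (2) follows from \ref{exist}. Assume (2), and let $x$ be in the kernel of the map in (1). Choose a unital monomorphism $\theta:C\to{\cal R}$. There is a separable weakly dense unital $C^*$-subalgebra $A\subset{\cal R}$ containing $\theta(C)$ such that $x=\imath_*x'$, where $x'\in KK(C,A)$ and $x'_*[1]=0$.

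The factor ${\cal R}$ has the Dixmier property and strict comparison. By adjoining, countably many times, witnesses for countable dense sets, we may enlarge $A$ so that it has both properties. Then $A$ is simple with a unique trace and $\Ab={\cal R}$, so $A\in\cS$.

The pair $([\theta]+x',\theta_T)$ satisfies the conditions in (2), so it is induced by a monomorphism. By \ref{exist}, $\imath_*([\theta]+x')=[\theta_T]=\imath_*[\theta]$. Hence $x=0$.
\end{proof}

\section{Rotation classes and asymptotic unitary equivalence}

\begin{df}\label{defrot}
Put
$$
\Rot(C,A)={\rm coker}\big(\lim\nolimits_*:KK^1(C,P)\to KK^1(C,\Ab)\big).
$$
Thus we divide by the classes which are trace norm limits of norm continuous paths in $A$. By \ref{paths}, the boundary map $\partial$ of (\ref{tk}) identifies $\Rot(C,A)$ with the kernel of $KK(C,J)\to KK(C,E)$.

Let $\phi,\psi:C\to A$ be unital monomorphisms with $\phi_T=\psi_T$, and put $\theta=\imath\circ\phi$. By \ref{sum}(3), there is $v\in U(\Aas)$ such that $\Ad v\circ\psi$ is a lift of $\theta$. Put
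$$
z(\phi,\psi)=[\Ad v\circ\psi,\phi]\in KK(C,J).
$$
The map $j_*:KK(C,J)\to KK(C,E_\theta)$ is injective, since $\phi$ splits $\pi$. So \ref{lifts}(2) shows that $z(\phi,\psi)$ does not depend on $v$. By \ref{sum}(3), its image in $KK(C,E)$ is $\jmath_*([\psi]-[\phi])$.

If also $[\phi]=[\psi]$, it follows that $z(\phi,\psi)=\partial x$ for some $x\in KK^1(C,\Ab)$. The \emph{rotation class} $\rot(\phi,\psi)$ is the image of $x$ in $\Rot(C,A)$.

Unitaries of $\Aas$ act trivially on $KK(C,J)$. So the rules for Cuntz pairs give
\begin{equation}\label{add}
\begin{aligned}
\rot(\phi_1,\phi_2)+\rot(\phi_2,\phi_3)&=\rot(\phi_1,\phi_3),\\
\rot(\phi\circ\alpha,\psi\circ\alpha)&=\alpha^*\rot(\phi,\psi),
\end{aligned}
\end{equation}
where $\alpha$ is any unital monomorphism from a separable amenable \CA\ into $C$.
\end{df}

\begin{thm}\label{main}
Let $C$ be a unital separable amenable \CA, let $A\in\cS$, and let $\phi:C\to A$ be a unital monomorphism.

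{\rm (1)} A unital monomorphism $\psi:C\to A$ is asymptotically unitarily equivalent to $\phi$ if and only if
$$
[\phi]=[\psi]\ \text{ in }KK(C,A),\qquad\phi_T=\psi_T\qquad\text{and}\qquad\rot(\phi,\psi)=0.
$$

{\rm (2)} The map $\psi\mapsto\rot(\phi,\psi)$ induces a bijection onto $\Rot(C,A)$ from the set of asymptotic unitary equivalence classes of unital monomorphisms $\psi$ with $[\psi]=[\phi]$ and $\psi_T=\phi_T$.
\end{thm}

\begin{proof}
Put $\theta=\imath\circ\phi$.

(1) If $\phi\sim\psi$, then $\phi=\Ad v\circ\psi$ for some $v\in U(\Aas)$. So $\phi_T=\psi_T$, $[\phi]=[\psi]$ by (\ref{inj}), and $z(\phi,\psi)=0$. Conversely, the three conditions give $z(\phi,\psi)=0$. So the lifts $\phi$ and $\Ad v\circ\psi$ in \ref{defrot} have the same class in $KK(C,E_\theta)$. By \ref{lifts}(2) they are unitarily equivalent in $\Aas$, and hence $\phi\sim\psi$.

(2) The map is well defined and injective by (1) and (\ref{add}). Let $x\in KK^1(C,\Ab)$, and put
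$$
\sigma=[\phi]+j_*\partial x\in KK(C,E_\theta).
$$
Conditions (a) and (b) of \ref{real} hold with $\kappa=[\phi]$. Each $\hat r$ is an endomorphism of the extension (\ref{tk}) which is the identity on $\Ab$, so $\hat r_*\partial x=\partial x$. Also $\hat r\circ\phi=\phi$. Thus (c) holds.

By \ref{real}, there is $\psi$ with $[\psi]=[\phi]$ and $\psi_T=\phi_T$ such that some $\Ad v\circ\psi$ is a lift of $\theta$ with class $\sigma$. Then $z(\phi,\psi)=\partial x$.
\end{proof}

\begin{NN}\label{classical}
We recall the rotation map, as in \cite[\S3]{Lin}. Suppose that $[\phi]=[\psi]$ and $\phi_T=\psi_T$. The mapping torus
$$
M_{\phi,\psi}=\{g\in C([0,1],A):\ g(0)=\phi(c),\ g(1)=\psi(c)\text{ for some }c\in C\}
$$
has a quotient map $\pi_0:g\mapsto c$. On piecewise smooth unitaries, the formula
$$
R_{\phi,\psi}([g])(\tau)=\frac1{2\pi i}\int_0^1\tau(g'(t)g(t)^*)\,dt
$$
defines a homomorphism $K_1(M_{\phi,\psi})\to\Aff(T(A))$. Let ${\cal R}_0=\rho_A\circ\Hom(K_1(C),K_0(A))$. Composing $R_{\phi,\psi}$ with any splitting of $(\pi_0)_{*1}$ gives a well-defined element
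$$
\overline R_{\phi,\psi}\in\Hom(K_1(C),\Aff(T(A)))/{\cal R}_0.
$$

An element $x\in KK^1(C,B)$ induces a map $x_*:K_1(C)\to K_0(B)$. We fix signs so that, for any extension with quotient $B$, the boundary of $x$ induces $\exp\circ\,x_*$ on $K_1(C)$. Here $\exp[p]=[e^{2\pi ih}]$ for a self-adjoint lift $h$ of $p$.

Traces are constant along a continuous path of projections. So $\rho_{\Ab}\circ\lim_*=\rho_A\circ({\rm ev}_0)_*$ on $K_0(P)$. It follows that $x\mapsto\rho_{\Ab}\circ x_*$ induces a homomorphism
$$
\Phi:\Rot(C,A)\to\Hom(K_1(C),\Aff(T(A)))/{\cal R}_0.
$$
\end{NN}

\begin{lem}\label{agree}
$\Phi(\rot(\phi,\psi))=\overline R_{\phi,\psi}$.
\end{lem}

\begin{proof}
Let $N_0\subset N$ and $P_0\subset P$ consist of the functions vanishing at $0$. Put
$$
V=C([0,\infty),\Aff(T(A)))\big/C_0([0,\infty),\Aff(T(A))),
$$
and regard $\Aff(T(A))$ as the subgroup of constants. To a unitary $u\in1+M_k(N_0)$, assign the function whose value at $t$ is the de la Harpe--Skandalis determinant \cite{HS} of the path $u|_{[0,t]}$. This assignment is additive. It sends $e^{2\pi ih}$ to the function $t\mapsto(\tau\mapsto\tau(h(t))-\tau(h(0)))$, which tends to $0$ if $h\in M_k(N_0)$. So it defines a homomorphism $\Delta:K_1(N_0)\to V$.

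Consider the extensions
$$
0\to N_0\to P_0\stackrel{\lim}{\longrightarrow}\Ab\to0\qquad\text{and}\qquad0\to N_0\to N\stackrel{{\rm ev}_0}{\longrightarrow}A\to0,
$$
with boundary maps $\partial_0$ and $\partial_1$. The same formula shows that $\Delta\circ\exp=\rho_{\Ab}$ for the first and $\Delta\circ\exp=-\rho_A$ for the second.

Let $v$ and $\Psi$ be as in \ref{sum}(3). Define $\mu:M_{\phi,\psi}\to P$ by
$$
\mu(g)(t)=g(t)\quad(t\le1),\qquad\mu(g)(t)=\Psi(\pi_0(g))(t-1)\quad(t\ge1).
$$
Then $(\mu,\phi\circ\pi_0)$ is a Cuntz pair for the ideal $N_0$. Since $[\phi]=[\psi]$, there is $\sigma\in KK(C,M_{\phi,\psi})$ with $(\pi_0)_*\sigma=[\id_C]$. Let $y\in KK(C,N_0)$ be the product of $\sigma$ and $[\mu,\phi\circ\pi_0]$. A path of the form $v(t)uv(t)^*$ has determinant zero. Hence
\begin{equation}\label{det}
\Delta\circ y_*=R_{\phi,\psi}\circ\sigma_*\quad\text{on }K_1(C).
\end{equation}

Replacing $\mu(g)(t)$ by $\mu(g)(t+s)$, $s\in[0,1]$, gives a homotopy of Cuntz pairs for the ideal $N$. It is point-norm continuous because $v$ is Lipschitz, and it ends at $(\Psi\circ\pi_0,\phi\circ\pi_0)$. So $y$ maps to $z(\phi,\psi)$ in $KK(C,N)\cong KK(C,J)$.

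If $z(\phi,\psi)=\partial x$, then $\partial_0x$ has the same image. Therefore $y=\partial_0x+\partial_1w$ for some $w\in KK^1(C,A)$. By (\ref{det}),
$$
R_{\phi,\psi}\circ\sigma_*=\rho_{\Ab}\circ x_*-\rho_A\circ w_*,
$$
and the last term lies in ${\cal R}_0$.
\end{proof}

\begin{cor}\label{uct}
Let $C$ be a unital separable amenable \CA\ which satisfies the UCT, and let $A\in\cS$.

{\rm (1)} Two unital monomorphisms $\phi,\psi:C\to A$ are asymptotically unitarily equivalent if and only if
$$
[\phi]=[\psi]\ \text{ in }KK(C,A),\qquad\phi_T=\psi_T\qquad\text{and}\qquad\overline R_{\phi,\psi}=0.
$$

{\rm (2)} A pair $(\kappa,\gamma)$ is induced by a unital monomorphism $\phi$ if and only if $\kappa_*[1]=[1]$, $\gamma$ is faithful and {\rm (\ref{K0})} holds. In that case $\psi\mapsto\overline R_{\phi,\psi}$ is a bijection from the classes inducing $(\kappa,\gamma)$ onto $\Hom(K_1(C),\Aff(T(A)))/{\cal R}_0$.
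\end{cor}

\begin{proof}
We have $K_1(\Ab)=0$, and $K_0(\Ab)=\Aff(T(A))$ is divisible. The UCT remains valid for a nonseparable second variable (see \cite[Appendix B]{CGSTW}). It gives
$$
KK^i(C,\Ab)\cong\Hom(K_i(C),\Aff(T(A))),\qquad i=0,1.
$$
So $\imath_*\kappa=[\gamma]$ is equivalent to (\ref{K0}), and $\Phi$ is surjective.

The UCT also shows that $KK^1(C,A)\to\Hom(K_1(C),K_0(A))$ is surjective. Hence every element of ${\cal R}_0$ comes from $KK^1(C,A)$, and so from $KK^1(C,P)$. Thus $\Phi$ is an isomorphism. Now apply \ref{exist}, \ref{main} and \ref{agree}.
\end{proof}

In particular, the condition on $U(C)/CU(C)$ in the criterion of \cite{Lin} follows from the other three.

\section{Classification of simple amenable \CA s}

The first lemma is an asymptotic form of Elliott's one-sided intertwining argument (compare \cite[2.3.5]{RoB}).

\begin{lem}\label{inter}
Let $\phi:A\to B$ and $\psi:B\to A$ be unital homomorphisms between unital separable \CA s. If $\psi\circ\phi\sim\id_A$ and $\phi\circ\psi\sim\id_B$, then $\phi$ is asymptotically unitarily equivalent to an isomorphism.
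\end{lem}

\begin{proof}
Let $x_t$ and $y_t$ be unitary paths with $\Ad x_t\circ\psi\circ\phi\to\id_A$ and $\Ad y_t\circ\phi\circ\psi\to\id_B$. Put $z_t=y_t\phi(x_t)^*$. Then
$$
\|[z_t,\phi(a)]\|\to0\quad\text{and}\quad\|z_t^*bz_t-\phi(x_t\psi(b)x_t^*)\|\to0\qquad(a\in A,\ b\in B).
$$
Let ${\cal F}\subset A$ and ${\cal G}\subset B$ be finite and let $\ep>0$. Consider the path $z_T^*z_t$, $t\in[T,T']$, where first $T$ and then $T'$ is taken large. It starts at $1$ and commutes with $\phi({\cal F})$ to within $\ep$. Its endpoint $w$ satisfies ${\rm dist}(w^*bw,\phi(A))<\ep$ for $b\in{\cal G}$.

Let $\{a_k\}$ and $\{b_k\}$ be dense in $A$ and $B$, and put $u_0=1$. Inductively choose such a path $w_n(s)$, $s\in[0,1]$, and put $u_{n-1+s}=u_{n-1}w_n(s)$, so that the following hold:

(i) $\|u_n^*b_ku_n-\phi(a_{k,n})\|<2^{-n}$ for $k\le n$ and some $a_{k,n}\in A$;

(ii) $w_n(s)$ commutes to within $2^{-n}$ with $\phi(a_k)$ for $k\le n$, and with $\phi(a_{k,m})$ for $k\le m<n$.

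\noindent By (ii), $\Ad u_t\circ\phi$ converges to a homomorphism $\alpha$, which is injective because $\phi$ is. By (i) and (ii), $\|\alpha(a_{k,n})-b_k\|\le2^{-n+1}$. So $\alpha$ is surjective.
\end{proof}

\begin{thm}\label{iso}
Let $A$ and $B$ be finite unital separable simple amenable ${\cal Z}$-stable \CA s. Let $\kappa\in KK(A,B)$ be invertible with $\kappa_*[1_A]=[1_B]$, and let $\gamma:T(B)\to T(A)$ be an affine homeomorphism. There is an isomorphism $A\to B$ inducing $(\kappa,\gamma)$ if and only if
$$
\imath_*\kappa=[\gamma]\quad\text{in }KK(A,\overline B).
$$
Moreover, every unital monomorphism inducing $(\kappa,\gamma)$ is asymptotically unitarily equivalent to an isomorphism.
\end{thm}

\begin{proof}
Both algebras are in $\cS$, and $\gamma$ is faithful because $A$ is simple. By \ref{exist} it suffices to prove the last statement. Let $\phi:A\to B$ induce $(\kappa,\gamma)$. The map $\phi^*:KK^*(B,\cdot)\to KK^*(A,\cdot)$ is a natural isomorphism. In particular it gives an isomorphism $\Rot(B,A)\to\Rot(A,A)$.

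Let $\theta:B\to\Ab$ satisfy $\theta_T=\gamma^{-1}$. Then $\theta\circ\phi$ and $\imath:A\to\Ab$ induce the same map on traces. By \ref{sum}(1),
$$
\phi^*[\gamma^{-1}]=[\theta\circ\phi]=[\imath]=\phi^*(\imath_*\kappa^{-1}).
$$
So $\imath_*\kappa^{-1}=[\gamma^{-1}]$. By \ref{exist}, some $\psi_0:B\to A$ induces $(\kappa^{-1},\gamma^{-1})$. By \ref{main}(2), there is $\psi:B\to A$ inducing the same pair such that
$$
\phi^*\rot(\psi_0,\psi)=\rot(\psi_0\circ\phi,\id_A).
$$
By (\ref{add}), $\rot(\psi\circ\phi,\id_A)=0$. So $\psi\circ\phi\sim\id_A$ by \ref{main}(1).

The same argument applied to $\psi$ gives $\phi':A\to B$ with $\phi'\circ\psi\sim\id_B$. Then $\phi'\sim\phi'\circ\psi\circ\phi\sim\phi$, and so $\phi\circ\psi\sim\id_B$. Now apply \ref{inter}.
\end{proof}

The last statement of Theorem \ref{iso} sharpens \cite[Theorem A]{Sch2}, where the isomorphism obtained is approximately unitarily equivalent to the given embedding. For algebras with a unique trace the theorem takes the following form.

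\begin{cor}
Let $A$ and $B$ be unital separable simple amenable ${\cal Z}$-stable \CA s, each with a unique tracial state. Let $\pi_A:A\to{\cal R}$ and $\pi_B:B\to{\cal R}$ be any unital embeddings. Then $A\cong B$ if and only if there is an invertible $\kappa\in KK(A,B)$ with
$$
\kappa_*[1_A]=[1_B]\quad\text{and}\quad(\pi_B)_*\kappa=[\pi_A]\ \text{ in }KK(A,{\cal R}).
$$
\end{cor}

\begin{proof}
By Connes' theorem, $\overline B\cong{\cal R}$. By \ref{sum}(1), $[\pi_B]=[\imath]$, and $[\pi_A]$ is the class of the unique trace map. Apply \ref{iso}.
\end{proof}

\begin{cor}
Let $A$ be a finite unital separable simple amenable ${\cal Z}$-stable \CA, and let ${\rm AInn}(A)$ be its group of asymptotically inner automorphisms. Let $G(A)$ be the set of pairs $(\kappa,\gamma)$ as in Theorem \ref{iso}, with $B=A$, which satisfy $\imath_*\kappa=[\gamma]$. Then $G(A)$ is a group under composition, and there is an exact sequence
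$$
0\to\Rot(A,A)\to{\rm Aut}(A)/{\rm AInn}(A)\to G(A)\to1.
$$
\end{cor}

\begin{proof}
By \ref{iso}, $G(A)$ is the image of ${\rm Aut}(A)$. By \ref{main} and \ref{iso}, the map $\alpha\mapsto\rot(\id_A,\alpha)$ is a bijection from the kernel of ${\rm Aut}(A)/{\rm AInn}(A)\to G(A)$ onto $\Rot(A,A)$. For $\alpha$ and $\beta$ in this kernel, (\ref{add}) gives
$$
\rot(\id_A,\alpha\circ\beta)=\rot(\id_A,\beta)+\beta^*\rot(\id_A,\alpha).
$$
Since $[\beta]=[\id_A]$, the map $\beta^*$ is the identity. So the bijection is a homomorphism.
\end{proof}

\begin{rem}
We have not decided whether the maps
$$
KK^i(C,\Ab)\to\Hom(K_i(C),\Aff(T(A))),\qquad i=0,1,
$$
are bijective for every separable amenable $C$. Injectivity for $i=0$ would turn Theorem \ref{iso} into Conjecture D of \cite{Sch2} for finite algebras. Similarly, by \ref{main} and \ref{agree}, if $C$ embeds unitally into $A$, then the criterion in \ref{uct}(1) is valid for $C$ and $A$ exactly when $\Phi$ is injective. Theorems \ref{exist}, \ref{main} and \ref{iso} do not depend on the answers to these questions.
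\end{rem}

\end{document}
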